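\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\I}{\mathcal{I}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\v}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dl}{\dim_{\mathrm{L}}}

\title{The dimension of overlapping nonlinear attractors in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider dominated iterated function systems of real analytic maps of the plane, with arbitrary overlaps. We assume that the attractor lies on no analytic curve and that no analytic line field is invariant. For polynomial or rational maps we prove that the dimension of every pushforward Bernoulli measure equals its Lyapunov dimension, formed with the random walk entropy. In the absence of exact overlaps, the Hausdorff and box dimensions of the attractor are therefore given by the singular value pressure. For general analytic maps the same holds under a doubly exponential separation condition. We also treat systems with triangular derivatives.
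\end{abstract}

\section{Overlaps and the Lyapunov dimension}

By an iterated function system (IFS) we mean a finite collection $\{S_i\}_{i\in\I}$ of injective contractions of the square $\Omega=[0,1]^2$. Its attractor is the non-empty compact set determined by $F=\bigcup_i S_i(F)$. Each $\omega\in\I^\N$ codes a point $\Pi(\omega)=\lim_n S_{\omega_1}\circ\cdots\circ S_{\omega_n}(0)$ of $F$, and pushing a Bernoulli measure forward by $\Pi$ gives a measure $\mu$ on $F$. The IFS has \emph{exact overlaps} if two different finite words give the same composition.

The measure $\mu$ is exact dimensional, with dimension $\dim\mu$, if
\[
\lim_{r\to0}\frac{\log\mu(B(z,r))}{\log r}=\dim\mu
\]
for $\mu$-almost every $z$. A Ledrappier-Young formula shows that this limit exists and expresses it through Lyapunov exponents and certain projection entropies. When the pieces $S_i(F)$ overlap, these entropies are as hard to compute as the dimension itself. One expects that, barring an evident obstruction, they are as large as possible. The resulting value is called the Lyapunov dimension.

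For conformal maps, exact dimensionality is due to Feng and Hu \cite{fh}. On the line, the expected value was obtained under exponential separation by Hochman \cite{ho} for similarities and by Rapaport \cite{rap} for analytic maps. The exact overlaps conjecture, which removes the separation assumption for similarities, was proved very recently in \cite{oa} and by Kittle and Kogler \cite{kk}.

For affine maps, the general Ledrappier-Young formula is due to Feng \cite{feng}. B\'ar\'any, Hochman and Rapaport \cite{bhr} obtained the expected value for irreducible planar systems with the strong open set condition. Hochman and Rapaport \cite{hr} then allowed overlaps, assuming exponential separation and that the attractor is not contained in a conic. For higher dimensions see \cite{lpz}.

Much less is known when the maps are neither conformal nor affine. Jurga and Lee \cite{jl} proved a Ledrappier-Young formula for the strongly separated triangular systems of Falconer, Fraser and Lee \cite{ffl}. Brown and Rodriguez Hertz \cite{brh} have since proved exact dimensionality for contracting stationary measures. The value of the dimension has been found under transversality assumptions in \cite{fs,bk}, and Li, Pan, Tong and Xu \cite{lptx} have recently studied it for surface repellers and nonlinear planar attractors. We know of no dimension formula for individual nonlinear, non-conformal systems that needs no separation of any kind.

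Here we prove such a formula in the plane. It gives the analogue of the exact overlaps conjecture for non-degenerate dominated systems of polynomial or rational maps, and a nonlinear version of the Hochman-Rapaport theorem for analytic maps. The main idea is the following. Suppose that two compositions are extremely close, and append the same random word to both. They then differ locally by a small translation in the strongly contracted direction, and the length of this translation has positive entropy as the word varies. A single pair of maps therefore suffices for Hochman's inverse theorem, however small their distance is.

Several steps adapt earlier ideas. The treatment of projections follows \cite{ho,bhr}. Lemma \ref{curves} is a higher order version of the fact, proved in \cite{hr}, that the weak direction is a function of the point, and we prove it by C\'ordoba's $L^2$ method \cite{cor}. Truncating Taylor series to control entropy comes from \cite{rap}. Non-concentration of derivative cocycles is familiar from work on Fourier decay \cite{bd,bs}.

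The results are stated in \S2. In \S3 we set up the geometry and quote the inverse theorem. The proofs occupy \S4.

\section{The setting and statement of results}

For a word $w=w_1\dots w_n\in\I^n$ we put $|w|=n$ and $S_w=S_{w_1}\circ\cdots\circ S_{w_n}$. The first $n$ letters of $\omega$ are denoted by $\omega|n$. Logarithms are in base $2$.

\begin{defn}
An IFS is \textbf{analytic} if each $S_i$ is real analytic on $\Omega$, with $DS_i(z)$ invertible and of norm less than $1$ for all $z\in\Omega$. It is \textbf{dominated} if for some $\kappa>0$ every $DS_i(z)$ maps each line of slope in $[-\kappa,\kappa]$ to a line of slope in $(-\kappa,\kappa)$. It is \textbf{tame} if at least one of the following holds:
\begin{enumerate}
\item the coordinates of every $S_i$ are rational functions;
\item there is $C>1$ such that, for infinitely many $n$, any $v,v'\in\I^n$ with $S_v\ne S_{v'}$ satisfy $\sup_\Omega|S_v-S_{v'}|\ge2^{-C^n}$.
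\end{enumerate}
\end{defn}

We say that $F$ \emph{lies on an analytic curve} if some non-zero real analytic function on $\Omega$ vanishes on $F$. A line field $\ell$ on $\Omega$ is \emph{invariant} if $DS_i(z)\ell(z)=\ell(S_iz)$ for all $i$ and $z$.

Fix a positive probability vector $p=(p_i)_{i\in\I}$ and let $\mu=p^\N\circ\Pi^{-1}$. The limits in the next two definitions exist by subadditivity.

\begin{defn}[Entropy]
The random walk entropy is $h=\lim_n\frac1nH(S_{\omega|n})$, where $H$ is Shannon entropy and $\omega$ has law $p^\N$. Without exact overlaps, $h=H(p)=-\sum p_i\log p_i$.
\end{defn}

\begin{defn}[Lyapunov exponents]
Let $\alpha_1(w)\ge\alpha_2(w)$ be the singular values of $DS_w(0)$. The Lyapunov exponents are the almost sure limits $\chi_k=-\lim_n\frac1n\log\alpha_k(\omega|n)$, and the Lyapunov dimension is
\[
\dl\mu=\min\Big\{\frac h{\chi_1},\ 1+\frac{h-\chi_1}{\chi_2},\ 2\Big\}.
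\]
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $\{S_i\}$ be a tame, dominated, analytic IFS. Suppose that $F$ lies on no analytic curve and that there is no invariant analytic line field. Then $\mu$ is exact dimensional and $\dim\mu=\dl\mu$.
\end{thm}

Put $\phi^s(w)=\alpha_1(w)^{\min\{s,1\}}\alpha_2(w)^{\max\{s-1,0\}}$, and let $s_0$ be the zero of the singular value pressure $s\mapsto\lim_n\frac1n\log\sum_{|w|=n}\phi^s(w)$.

\begin{cor}\label{sets}
If in addition there are no exact overlaps, then $\dim_{\mathrm H}F=\dim_{\mathrm B}F=\min\{2,s_0\}$.
\end{cor}

The systems in \cite{ffl,jl} are dominated, but they preserve the vertical line field. For them we have a second result. Let $\pi$ be projection to the first coordinate, so that $\pi(\mu)$ is exact dimensional by \cite{fh}.

\begin{thm}\label{tri}
Let $S_i(x,y)=(f_i(x),g_i(x,y))$ be a tame, dominated, analytic IFS. Suppose that $F$ lies on no analytic curve and that the only invariant analytic line field is the vertical one. Suppose also that there is no non-vanishing analytic function $\Theta$ on $\Omega$ for which every $(\Theta\circ S_i)\,\partial_yg_i/\Theta$ is constant. If $\dim\pi(\mu)=\min\{1,h/\chi_1\}$, then $\mu$ is exact dimensional and
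\[
\dim\mu=\dl\mu=\min\Big\{2,\ \frac h{\chi_2}+\frac{\chi_2-\chi_1}{\chi_2}\dim\pi(\mu)\Big\}.
\]
\end{thm}

The condition on $\dim\pi(\mu)$ holds whenever $\{f_i\}$ is exponentially separated \cite[Theorem 1.2]{rap}. The conclusion is the formula of \cite{jl}, truncated at $2$, with strong separation removed.

Neither geometric hypothesis of Theorem \ref{main} can be dropped, as is shown by self-affine subsets of a parabola and by Bedford-McMullen carpets. We do not decide whether domination or tameness can be dropped.

The hypotheses can be checked by hand. For any $b_2,b_3\in[0,0.49]\times[0,0.7]$, take
\[
S_1=\Big(\frac x2,\frac y{20}\Big),\qquad S_2=\Big(\frac x2+\frac{y^2}{100},\frac x4+\frac y{20}\Big)+b_2,\qquad S_3=\Big(\frac x2,\frac{1-x}4+\frac y{20}\Big)+b_3 .
\]
The three derivatives send the slopes $[-1,1]$ into three disjoint subintervals of $(-1,1)$. So the system is dominated and has no exact overlaps. The numbers $2^{-j}20^{-k}$ are distinct, so no non-zero analytic function vanishes on the $S_1$-orbit of $S_2S_3(0)$. None of them equals $10^{\pm1}$, so the only analytic line fields invariant under $S_1$ are the horizontal and vertical ones, and $S_2$ preserves neither. Thus Corollary \ref{sets} applies for every choice of the translations.

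\section{Preliminaries}

From now on we assume the hypotheses of Theorem \ref{main} or Theorem \ref{tri}. The positive constants $c,C$ depend only on the IFS and $p$, and may change from line to line. We write $A\lesssim B$ for $A=O(B)$, and $A\asymp B$ for $A\lesssim B\lesssim A$. A \emph{past} is a left-infinite word $\xi$. Random words and pasts have independent letters with law $p$, and are independent of each other unless stated otherwise. We write \emph{whp} for ``with probability tending to $1$''.

For $z=(x,y)$ and a slope $L$, define $\lambda_1$, $\lambda_2$ and the lifted maps $\hat S_w$ by
\[
DS_w(z)(1,L)=\lambda_1(w,z,L)\,(1,L'),\qquad \lambda_1\lambda_2=\det DS_w(z),\qquad\hat S_w(z,L)=(S_wz,L').
\]
Both $\lambda_k$ are multiplicative cocycles over the lifted maps, and $\partial L'/\partial L=\lambda_2/\lambda_1$.

Let $U$ be the open $r_0$-neighbourhood of $\Omega$ in $\C^2$ and let $\hat U=U\times\{L\in\C:|L|<\kappa\}$. For small $r_0$ the maps $S_i$ and $\hat S_i$ are holomorphic and injective near the closures of $U$ and $\hat U$. Moreover, every $\hat S_i$ maps $\hat U$ into a fixed smaller product domain $\hat U'=U'\times\{|L|<\kappa'\}$, where $\Omega\subset U'\Subset U$ and $\kappa'<\kappa$. By the Schwarz lemma,
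\begin{equation}\label{contr}
\|D\hat S_w\|\lesssim2^{-c|w|}\quad\text{and}\quad|\lambda_2(w,\cdot)/\lambda_1(w,\cdot)|\lesssim2^{-c|w|}\qquad\text{on }\hat U.
\end{equation}
This gives bounded distortion: $\lambda_k(w,\hat z)/\lambda_k(w,\hat z')=1+O(|\hat z-\hat z'|)$. We put $\lambda_k(w)=|\lambda_k(w,0)|$, so that $\lambda_k(w)\asymp\alpha_k(w)$ and $0<\chi_1<\chi_2$. The lifted system has an attractor $\hat F$ and a measure $\hat\mu$, which project to $F$ and $\mu$. For small $\rho$ the inverse function theorem gives
\begin{equation}\label{balls}
S_w(B(z,\rho))\supset B(S_wz,2^{-C|w|}\rho)\qquad(z\in U),
\end{equation}
and likewise for $\hat S_w$.

For a bounded holomorphic map $\psi\not\equiv0$ on $\hat U$ or on $U$, let
\[
N(\psi)=\log\sup_{\hat U}|\psi|-\log\sup_{\hat U'}|\psi|.
\]
Tameness is used only through the fact that, for infinitely many $n$,
\begin{equation}\label{tame}
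N(S_v-S_{v'})\le C^n\qquad\text{whenever }v,v'\in\I^n\text{ and }S_v\neq S_{v'}.
\end{equation}
This is immediate in the second case of the definition. In the first, a coordinate of $S_v-S_{v'}$ is a quotient of coprime polynomials of degree at most $C^n$, whose denominator has no zeros in a fixed neighbourhood of $\overline U$. The Bernstein-Walsh and Harnack inequalities then give \eqref{tame}.

Each past determines a nonlinear projection along the strongly contracted direction.

\begin{lma}\label{geom}
For each past $\xi$ there is a holomorphic function $\pi_\xi$ on $U$, real at real points, such that the following hold uniformly.
\begin{enumerate}[(a)]
\item $\pi_\xi\circ S_w=r(\xi,w)\pi_{\xi w}+\pi_\xi(S_w0)$, where $|r(\xi,w)|\asymp\lambda_1(w)$. If $\xi$ and $\xi'$ end in the same $j$ letters, then $\pi_\xi-\pi_{\xi'}$ and $r(\xi,w)/r(\xi',w)-1$ are $O(2^{-cj})$.
\item $(\pi_\xi,y)$ is bi-Lipschitz on $\Omega$, and is a holomorphic chart on balls of a fixed radius about points of $\Omega$. From the chart of $\xi w$ to that of $\xi$, the map $S_w$ has the form $(t,y)\mapsto(rt+b,g(t,y))$, with $|\partial_tg|\lesssim\lambda_1(w)$ and $|\partial_yg|\asymp\lambda_2(w)$.
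\item $|S_wz-S_wz'|\asymp\lambda_1(w)|\pi_{\xi w}z-\pi_{\xi w}z'|+\lambda_2(w)|z-z'|$ for $z,z'\in\Omega$.
\end{enumerate}
\end{lma}

\begin{proof}
Let $v$ run through the suffixes of $\xi$, and put $\pi_\xi=\lim\,(x\circ S_v-x(S_v0))/\lambda_1(v,0)$. The derivative of this expression along $(1,L)$ is $\lambda_1(v,z,L)/\lambda_1(v,0)$. By \eqref{contr} it converges exponentially to a limit of modulus $\asymp1$. This gives (a) and the first part of (b). The rest of (b) follows by comparing Jacobian determinants, and (b) gives (c) for nearby points. For general points, first apply a bounded number of the last letters of $w$.
\end{proof}

The non-degeneracy hypotheses enter only through the next two lemmas.

\begin{lma}\label{zariski}
No holomorphic function $\psi\not\equiv0$ on $\hat U$ vanishes on $\hat F$.
\end{lma}

\begin{proof}
We may assume that $\psi$ is real at real points. If all $\partial_L^j\psi$ vanish on $\hat F$, then $\psi(\cdot,L)$ vanishes on $F$ for every $L$, so $\psi\equiv0$. Otherwise, replacing $\psi$ by a derivative, we may assume that $\partial_L\psi\ne0$ at some point of $\hat F$. Near that point $\hat F$ lies in the graph of an analytic line field. Pull this field back by a word $w$ with $\hat S_w(\hat U)$ close to the point. We get an analytic line field $\ell$ on $\Omega$ which has slope $L$ at $z$ for every $(z,L)\in\hat F$. The pullback of $\ell$ by any $S_i$ has the same property. So it agrees with $\ell$ on $F$, and hence on $\Omega$. Thus $\ell$ is invariant and not vertical, a contradiction.
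\end{proof}

\begin{lma}\label{twist}
\begin{enumerate}[(a)]
\item Let $\theta_w=d\lambda_2(w,\cdot)/\lambda_2(w,\cdot)$. For any word $w_1$, point $\hat z\in\hat U'$ and covector $\zeta$, and a random word $w_2$ of length at least $j$,
\[
\P\big(|\theta_{w_1w_2}(\hat z)-\zeta|<2^{-Cj}\big)\lesssim2^{-cj}.
\]
\item In the setting of Theorem \ref{main}, for $z,z'\in\Omega$ and a random past $\xi$,
\[
\P\big(|\pi_\xi z-\pi_\xi z'|<2^{-Cj}|z-z'|\big)\lesssim2^{-cj}.
\]
\end{enumerate}
\end{lma}

\begin{proof}
We have $\theta_{vw}=\theta_w+\hat S_w^*\theta_v$, so $\theta_\xi$ is defined for pasts by taking limits. The forms $\theta_\xi$ are not all equal. Indeed, in Theorem \ref{main} the line fields $\ker d\pi_\xi$ are not all equal, since a common one would be invariant, and the $dL$-component of $\theta_\xi$ at $(z,0)$ is $-\partial_y\pi_\xi/\partial_x\pi_\xi$. In Theorem \ref{tri}, equality would make $\Theta=\lim\lambda_2(v,\cdot)/\lambda_2(v,0)$ independent of the past, and this $\Theta$ is excluded by hypothesis.

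The set of points at which all $\theta_\xi$ agree is closed and forward invariant. If it were non-empty it would contain $\hat F$, contradicting Lemma \ref{zariski}. By compactness there are $l$ and $\eps_0>0$ such that for every $\hat z\in\hat U'$ and $\zeta$, some $v\in\I^l$ satisfies $|\theta_{v'v}(\hat z)-\zeta|\ge\eps_0$ for all words $v'$. Reveal $w_2$ from the right in blocks of length $l$. Once a suffix $w$ is known, the next block forces $|\theta_{w_1w_2}(\hat z)-\zeta|\ge\eps_02^{-C|w|}$ with probability at least $c$. This proves (a).

In the setting of Theorem \ref{main}, the same reasoning shows that the lines $\ker d\pi_\xi$ do not all agree at any point. So for nearby $z,z'$ some $v\in\I^l$ satisfies $|\pi_{\xi v}z-\pi_{\xi v}z'|\ge\eps_0|z-z'|$ for all $\xi$. Since $|\pi_{\xi w}z-\pi_{\xi w}z'|\gtrsim|\pi_\xi S_wz-\pi_\xi S_wz'|$, revealing the past in blocks proves (b).
\end{proof}

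We write $H$ and $I$ for entropy and mutual information, and $[x]_s=\lfloor2^{\lfloor s\rfloor}x\rfloor$, coordinatewise for vectors. If $D$ is a discrete random variable, $\P(D)$ denotes the probability of the value it takes. For random $\xi$ and $\omega$ put
\[
X=\Pi(\omega),\qquad T_1=\pi_\xi X,\qquad T_2=y(X),
\]
\[
h_0=I(\omega_1;X),\qquad h_1=I(\omega_1;T_1\mid\xi),\qquad\gamma_1=\frac{h_1}{\chi_1},\qquad\gamma_2=\frac{h_0-h_1}{\chi_2}.
\]
The map $(\xi,\omega)\mapsto(\xi\omega_1,\sigma\omega)$ is a two-sided Bernoulli shift. So the chain rule, injectivity and Lemma \ref{geom}(a) give
\begin{equation}\label{chain}
I(\omega|n;X)=nh_0,\qquad I(\omega|n;T_1\mid\xi)=nh_1.
\end{equation}
By the same factorisation and the ergodic theorem, almost surely
\begin{equation}\label{smb}
-\log\P(\omega|n\mid\xi,T_1)=n(H(p)-h_1)+o(n).
\end{equation}

For a probability measure $\alpha$ on $\R$, let $H_j(\alpha)$ be its entropy on dyadic intervals of length $2^{-j}$. A random level $j$ component of $\alpha$ is its normalised restriction to such an interval, chosen according to $\alpha$. We use Hochman's inverse theorem \cite{ho} in the following form.

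\begin{thm}\label{inverse}\cite[Theorem 3.2]{rap}
For $0<\eps<1$, $k\ge1$ and $0<\eta<\eta(\eps)$ there is $\delta>0$ such that the following holds for large $l$. Let $\alpha,\beta$ be probability measures on intervals of length $2^{-i}$, with $H_{i+l}(\beta)>\eps l$. Suppose that, for $j$ uniform in $\{i,\dots,i+l\}$, a random level $j$ component $\alpha'$ of $\alpha$ satisfies $H_{j+k}(\alpha')<(1-\eps)k$ with probability greater than $1-\eta$. Then $H_{i+l}(\alpha*\beta)\ge H_{i+l}(\alpha)+\delta l$.
\end{thm}

\section{Proofs}

Our first lemma says that an analytic function is almost constant on a typical cylinder as soon as the length of the cylinder exceeds $C\log N(\psi)$. For a small fixed $c_0>0$, call $\psi$ \emph{flat on $w$} if $\psi(\hat S_w0)\neq0$ and $|\psi\circ\hat S_w/\psi(\hat S_w0)-1|\le2^{-c_0|w|}$ on $\hat U$.

\begin{lma}\label{flat}
Let $\psi\not\equiv0$ be a bounded holomorphic function on $\hat U$, and let $w$ be a random word of length $a$. The probability that $\psi$ is not flat on $w$ is $O(N(\psi)2^{-ca})$.
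\end{lma}

\begin{proof}
We may assume that $\psi$ is not constant. Let $\varphi=(\log|\psi|-\log\sup|\psi|)/N(\psi)$, and let $\hat X\in\hat F$ be the point coded by $\omega$. Since $\hat S_i(\hat U)\subset\hat U'$, telescoping and \eqref{balls} give
\begin{equation}\label{tele}
\sum_{j<n}N(\psi\circ\hat S_{\omega|j})\le-N(\psi)\sup_{B(\hat X,2^{-Cn})}\varphi .
\end{equation}

We first show that $\hat\mu\{\psi=0\}=0$. If not, martingale convergence gives an $\omega$ with $\hat\mu\{\psi\circ\hat S_{\omega|j}=0\}\to1$. As $\psi$ vanishes to finite order at $\hat X$, the right side of \eqref{tele} is $O(n)$. So $N(\psi\circ\hat S_{\omega|j})$ is bounded along a subsequence. After normalisation, a further subsequence converges to a non-zero function vanishing on $\hat F$, contradicting Lemma \ref{zariski}. Pulling back by long words, we see that $\hat\mu$ gives no mass to any proper analytic subset of $\hat U$.

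The function $\varphi$ belongs to the set $\mathcal P$ of non-positive plurisubharmonic functions on $\hat U$ whose maximum on the closure of $\hat U'$ is at least $-1$. This set is compact in $L^1_{\rm loc}$, and the supremum over a relatively compact ball is a continuous function on it \cite{hor}. For $\varphi\in\mathcal P$ and a small fixed $\rho$, the quotient
\[
t^{-1}\Big(\sup_{B(\hat z,\rho)}\varphi-\sup_{B(\hat z,2^{-t}\rho)}\varphi\Big)
\]
decreases, as $t\to\infty$, to a fixed multiple of the Lelong number at $\hat z$. By Siu's theorem \cite{siu}, the set where the Lelong number is positive is a countable union of proper analytic sets, so it is $\hat\mu$-null. By Dini's theorem the $\hat\mu$-integral of the quotient tends to $0$ uniformly on $\mathcal P$.

By \eqref{tele} there is therefore an $n$ such that every $\psi$ has $\E N(\psi\circ\hat S_{\omega|j})\le N(\psi)/2$ for some $1\le j\le n$. Also $N(\psi\circ\hat S_{\omega|j})\lesssim N(\psi)$ for all $j\le n$. Iterating gives $\E N(\psi\circ\hat S_{w|a-1})\lesssim2^{-ca}N(\psi)$.

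Finally, suppose that $\sup|\psi_1|=1$ and $N(\psi_1)=\eps$ is small. For a suitable unimodular $b$, Harnack's inequality applied to $1-\mathrm{Re}(b\psi_1)$ gives $b\psi_1=1+O(\sqrt\eps)$ on $\hat U'$. The lemma now follows from Markov's inequality.
\end{proof}

To a holomorphic map $\v=(\v_1,\v_2):U\to\C^2$ we associate $\psi_\v(z,L)=\v_2(z)-L\v_1(z)$, which has $N(\psi_\v)\le N(\v)+O(1)$. Varying $L$ shows that
\begin{equation}\label{vector}
\sup_{S_w(U)}|\v|\lesssim2^{C|w|}|\psi_\v(\hat S_w0)|\lesssim2^{C|w|}\inf_{S_w(U)}|\v|\qquad\text{if $\psi_\v$ is flat on $w$.}
\end{equation}
The next lemma is the source of the random translations mentioned in \S1.

\begin{lma}\label{spread}
Let $w_1,w_2,w_3$ be random words of length $a\to\infty$, and let $m=\lfloor\delta_0a\rfloor$ with $\delta_0>0$ small and fixed. Then whp, conditionally on $(w_1,w_3)$, every value of $\big[\log|\lambda_2(w_1w_2,\hat S_{w_3}0)|\big]_m$ has probability at most $2^{-cm}$.
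\end{lma}

\begin{proof}
Let $w_2'$ be an independent copy of $w_2$, and put $\hat z=\hat S_{w_3}0$. Let $\psi$ be the holomorphic extension from real points of $\log|\lambda_2(w_1w_2,\cdot)/\lambda_2(w_1w_2',\cdot)|$, so that $|\psi|\lesssim a$. Let $j$ be a small fixed multiple of $m$.

By Lemma \ref{twist}(a), $|d\psi(\hat z)|\ge2^{-Cj}$ outside an event of probability $O(2^{-cj})$. In that case \eqref{balls} and Cauchy's estimate give $\sup|\psi\circ\hat S_{w_3|j}|\ge2^{-Cj}$, and so $N(\psi)\lesssim j$. Since $\psi$ is independent of $w_3$, Lemma \ref{flat} lets us also assume that $\psi$ is flat on $w_3|j$. Hence $|\psi(\hat z)|\ge2^{-Cj}>2^{-m}$ outside an event of probability $O(2^{-cm})$. This bounds the expected square of the largest conditional probability, and Markov's inequality completes the proof.
\end{proof}

We next prove the parts of the Ledrappier-Young formula that we need.

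\begin{lma}\label{ly}
Almost surely, the lower local dimension
\begin{enumerate}[(a)]
\item of $\mu$ at $X$ is at least $\gamma_1+\gamma_2$;
\item of $\pi_\xi(\mu)$ at $T_1$ is at least $\gamma_1$, so that $\gamma_1\le1$;
\item of the conditional law of $X$ given $(\xi,T_1)$, at $X$, is at least $\gamma_2$.
\end{enumerate}
\end{lma}

\begin{proof}
If $D,v$ are discrete random variables and each $Q(\cdot\mid D)$ is a probability vector, then
\begin{equation}\label{code}
\P\big\{\P(D)Q(v\mid D)>2^{\eps s}\P(v)\big\}\le2^{-\eps s},
\end{equation}
because on this event $\P(D,v)\le2^{-\eps s}\P(D)Q(v\mid D)$. By Lusin's theorem there are continuous positive probability vectors $q(z)$ and $q'(\xi,t)$ with
\begin{equation}\label{lusin}
-\E\log q_{\omega_1}(X)\le H(p)-h_0+\eps,\qquad-\E\log q'_{\omega_1}(\xi,T_1)\le H(p)-h_1+\eps.
\end{equation}
Let $n_k=\lfloor(1-\eps)s/\chi_k\rfloor$. Condition on $\xi$, and take $D=[X]_s$ and $v=\omega|n_1$. For each word $w$ choose $z_w\in\Omega$, with $[S_wz_w]_s=D$ if possible, and put
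\[
Q(v\mid D)=\prod_{0\le j<n_2}q_{v_{j+1}}(z_{v|j})\prod_{n_2\le j<n_1}q'_{v_{j+1}}\big(\xi(v|j),\pi_{\xi(v|j)}z_{v|j}\big).
\]
By Lemma \ref{geom}(c), replacing $z_{v|j}$ by $\Pi(\sigma^j\omega)$ almost surely changes the arguments by $o(1)$ as $s\to\infty$, uniformly in $j$. The ergodic theorem, \eqref{code} and the Borel-Cantelli lemma give, for large $s$,
\[
-\log\P(D)\ge n_2h_0+(n_1-n_2)h_1-O(\eps s)=(\gamma_1+\gamma_2-O(\eps))s.
\]
This proves (a). For (b) take $D=[T_1]_s$ and replace $n_2$ by $0$. For (c) condition on $(\xi,T_1)$, take $v=\omega|n_2$, and use \eqref{smb}.
\end{proof}

We shall need to control the measure in windows of scales at arbitrary depth. Put
\[
J_1(s,m)=-\log\P([T_1]_{s+m}\mid[T_1]_s,\xi),\qquad J_2(s,m)=-\log\P([T_2]_{s+m}\mid[T_2]_s,[T_1]_{s+m},\xi).
\]

\begin{lma}\label{uniform}
For $k=1,2$, we have $J_k(s,m)/m\to\gamma_k$ in $L^1$ as $m\to\infty$, uniformly in $s\ge0$.
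\end{lma}

\begin{proof}
It suffices to prove a lower bound in probability and an upper bound in mean. Let $v$ be the shortest prefix of $\omega$ with $\lambda_k(v)\le2^{-s}$. The rest of $\omega$ has law $p^\N$ and is independent of $(\xi,v)$. The law of $\xi v$ has uniformly bounded density with respect to that of $\xi$, since a given past has $O(1)$ suffixes $w$ with $\lambda_k(w)\asymp2^{-s}$.

Condition on $(\xi,v)$, and also on $T_1$ if $k=2$. By Lemma \ref{geom}, the conditioning variables in $J_k$ then take $O(1)$ values. The event $J_k<(\gamma_k-\eps)m$ thus confines $[T_k]_{s+m}$ to $O(2^{(\gamma_k-\eps)m})$ values. Pulled back by $S_v$, each value gives a set of diameter $O(2^{-m})$, in the range of $\pi_{\xi v}$ if $k=1$ and in a fibre of $\pi_{\xi v}$ if $k=2$. By Lemma \ref{ly}(b) or (c), the event has probability $o(1)$.

For the upper bound when $k=1$, condition on $\omega|n$ with $n=\lfloor m/\chi_1\rfloor$. By \eqref{chain} and Lemma \ref{geom}(a),
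\[
H([T_1]_{s+m}\mid\xi)\le nh_1+H([T_1]_s\mid\xi)+o(m).
\]
For $k=2$ put $E(s_1,s_2)=H([T_1]_{s_1},[T_2]_{s_2}\mid\xi)$, $n=\lfloor m/\chi_2\rfloor$ and $s'=s+m-\chi_1n$. Conditioning on $\omega|n$ and using Lemma \ref{geom}(c),
\[
E(s+m,s+m)\le nh_0+E(s',s)+o(m).
\]
Conditioning instead on the shortest prefix with $\lambda_1\le2^{-s'}$, and using Lemma \ref{ly}(b) as above,
\[
E(s+m,s)-E(s',s)\ge\gamma_1\chi_1n-o(m).
\]
Hence $\E J_2=E(s+m,s+m)-E(s+m,s)\le n(h_0-h_1)+o(m)$, as required.
\end{proof}

We now put the inverse theorem into the form in which it will be used. For a sequence of integers $m\to\infty$, consider bounded real random variables $R,R',\tau$, a further random variable $V$, and an integer $s$ determined by $V$. Call $R$ \emph{sparse} if there is $\theta<1$ with the following property. For all $i,k$ one can assign to each value of $(V,[R]_i)$ a list of $O(2^{\theta k})$ integers, so that the expected proportion of $i\in[s,s+m)$ for which $[R]_{i+k}$ is unlisted tends to $0$ when first $m\to\infty$ and then $k\to\infty$.

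\begin{lma}\label{rigid}
Suppose that $R$ is sparse, that $R'=R+\tau+O(2^{-s-m})$, and that
\[
I(\tau;R\mid V)=o(m),\qquad I(\tau;[R']_{s+m}\mid[R']_s,V)=o(m).
\]
Then $H([\tau]_{s+m}\mid[\tau]_s,V)=o(m)$.
\end{lma}

\begin{proof}
Suppose that this entropy is at least $4\eps m$ along a subsequence, where $3\eps<1-\theta$. Fix $\eta<\eta(\eps)$, then $k$ large, then $\delta$ as in Theorem \ref{inverse}, and then $l$ large. Let $\E_i$ denote the average over $s\le i\le s+m-l$. Let $\alpha_i,\beta_i$ be the conditional laws of $R,\tau$ given $W_i=(V,[R]_i,[\tau]_i)$. By the chain rule,
\begin{align*}
\E_iI([\tau]_{i+l};[R]_{i+l}\mid W_i)&\le\E_iI(\tau;[R]_{i+l}\mid[R]_i,V)=o(1),\\
\E_iH([\tau]_{i+l}\mid W_i)&\ge\E_iH([\tau]_{i+l}\mid[\tau]_i,R,V)\ge3\eps l .
\end{align*}
The second line shows that $H_{i+l}(\beta_i)>\eps l$ with probability at least $2\eps$. A component giving mass at least $1-\eps$ to listed intervals has entropy at most $(\theta+\eps)k+O(1)<(1-\eps)k$. So, by Markov's inequality, $\alpha_i$ satisfies the hypothesis of Theorem \ref{inverse} with probability at least $1-\eps$.

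By the first line and Pinsker's inequality, the conditional law of $([R]_{i+l},[\tau]_{i+l})$ is on average within $o(1)$ of a product in total variation. Convolution decreases entropy by at most $O(1)$. Therefore, with $O(1)$ independent of $l$,
\begin{align*}
\E_iH([R']_{i+l}\mid[R']_i,V)&\ge\E_i\E H_{i+l}(\alpha_i*\beta_i)-O(1)\\
&\ge\E_iH([R]_{i+l}\mid[R]_i,\tau,V)+\eps\delta l-O(1).
\end{align*}
Summing over $i$ gives, for large $m$,
\[
H([R']_{s+m}\mid[R']_s,V)\ge H([R]_{s+m}\mid[R]_s,\tau,V)+\eps\delta m/2 .
\]
On the right we may replace $R$ by $R'$ at a cost $O(1)$. This contradicts the last hypothesis.
\end{proof}

We now turn to families of nearly equal compositions.

\begin{defn}
Let $u$ be a random word and $Z$ a random variable on the same space. The \emph{cluster} of $Z$ is the support of the conditional law of $u$ given $Z$. We call $Z$ a \emph{cluster variable of radius $\rho$} if each cluster has a reference word $v_0\in\I^{|u|}$ such that every $v$ in the cluster satisfies $S_v=S_{v_0}\circ G_v$ on $U$, with $G_v$ holomorphic and $|G_v-\mathrm{id}|\le\rho$.
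\end{defn}

The position of a point carries almost no information about its word beyond the cluster.

\begin{lma}\label{cost}
Let $Z$ be a cluster variable of radius $o(1)$ for a random word $u$ of length $n$. Let $X$ have law $\mu$ and be independent of $(u,Z)$, and put $Y=S_uX$. Then $I(u;Y\mid Z)=o(n)$.
\end{lma}

\begin{proof}
Let $v$ be a conditionally independent copy of $u$ given $Z$. Then $(v,X)$ has the same law as $(u,X)$, and $Y=S_vX'$ for a real point $X'=X+o(1)$. By \eqref{lusin} and the continuity of $q$,
\[
H(v\mid Y)\le-\sum_{j<n}\E\log q_{v_{j+1}}(S_{v|j}^{-1}Y)\le n(H(p)-h_0+\eps)+o(n).
\]
So $I(Z;Y)\ge I(v;Y)\ge nh_0-o(n)$. By \eqref{chain}, $I(u;Y\mid Z)=nh_0-I(Z;Y)$.
\end{proof}

If clusters have large entropy, Lemma \ref{cost} suggests that the same point can be reached by two different maps in a cluster. The next lemma chooses such a pair so that the order of magnitude of their distance is essentially independent of the point.

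\begin{lma}\label{couple}
For a sequence of $n\to\infty$ let $D,G,W$ be random variables. Suppose that, given $D$, the variable $G$ takes $2^{O(n)}$ values, arranged as the leaves of a binary tree. Assume that $H(G\mid D)\gtrsim n$ and $I(G;W\mid D)=o(n)$. Then there is a probability law $\Q$ for $(D,A,G,G',W)$, under which $G$ and $G'$ descend from different children of the vertex $A$, such that:
\begin{enumerate}[(a)]
\item the marginal of $(D,A,G,W)$ is at most $O(1)\,\sigma_1\otimes\P(dW\mid D,G)$;
\item $\Q\le2^{o(n)}\sigma_2\otimes\P(dW\mid D,G)$ and $\Q\le2^{o(n)}\sigma_2\otimes\P(dW\mid D,G')$.
\end{enumerate}
Here $\sigma_1$ and $\sigma_2$ are probability laws for $(D,A,G)$ and $(D,A,G,G')$. Any given property of $(D,W)$ which holds whp may be required to hold $\Q$-almost surely.
\end{lma}

\begin{proof}
We condition on $D$ throughout and average over it at the end. Identify a vertex $A$ with the event that $G$ descends from it. Name its children $A^\pm$ so that $p_A=\P(A^-\mid A)\le1/2$. Put $q_A=\P(A^-\mid A,W)$ and $\Lambda(A)=\P(A\mid W)/\P(A)$.

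Choose $\eps_n\to0$ so slowly that $M=2^{\eps_nn}\to\infty$ and $\Lambda(G)\le M$ whp. This is possible because $\E\log^+\Lambda(G)\le I(G;W)+1$. Given $W$, the process $1/\Lambda(A)$ along the branch of $G$ is a supermartingale, and $\P(\Lambda(G)>M\mid A,W)$ is a martingale. By the maximal inequality the following event $\mathcal E$ holds whp: the given property holds, $\Lambda(G)\le M$, and every $A$ on the branch of $G$ satisfies
\[
\Lambda(A)\ge1/M\qquad\text{and}\qquad\P(\Lambda(G)>M\mid A,W)\le1/20.
\]
Let $\Q$ be the normalisation of the measure
\[
\frac{\log(1/p_A)}n\,\mathbf 1_{\{G\in A^-\}}\mathbf 1_{\mathcal E}\,\mathbf 1_{\{G'\in A^+,\ \Lambda(G')\le M\}}\,\P(G,dW)\,\P(G'\mid A,W).
\]
We claim that its mass is bounded below. The sum of $\log(1/p_A)$ over the $A$ with $G\in A^-$ has mean at least $H(G)/2$. It is at most $-\log\P(G)$, whose second moment is $O(n^2)$, so the complement of $\mathcal E$ contributes $o(n)$ to the mean. If $q_A>0.9$, the relative entropy of $(q_A,1-q_A)$ with respect to $(p_A,1-p_A)$ is at least $0.4\log(1/p_A)$. By the chain rule such vertices contribute at most $2.5\,I(G;W)=o(n)$. At every remaining vertex the conditions on $G'$ have probability at least $1/20$. This proves the claim.

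Now (a) is clear, and (b) follows from
\[
\P(G,dW)\,\P(G'\mid A,W)=\P(G)\P(G'\mid A)\,\frac{\Lambda(G)\Lambda(G')}{\Lambda(A)}\,\P(dW).\qedhere
\]
\end{proof}

We can now prove the central statement: clusters carry no entropy unless the strong direction is full.

\begin{prop}\label{key}
Suppose that $\gamma_2<1$, and fix $\eps>0$. For a sequence of $n\to\infty$, let $u$ be a random word of length $\asymp n$ and $Z$ a cluster variable of radius $2^{-\eps n}$. Suppose that distinct maps in a cluster satisfy $N(S_v-S_{v'})\le2^{O(n)}$. Then $H(S_u\mid Z)=o(n)$.
\end{prop}

\begin{proof}
\emph{Step 1: a reduction.} Let $c_1>0$ be a small constant. We claim that it is enough to treat the case where, for some $a\asymp n$,
\begin{equation}\label{small}
\rho\le2^{-a/c_1},\qquad\text{clusters contain at most $2^{c_1a}$ maps},\qquad N(S_v-S_{v'})\le2^{c_1a},
\end{equation}
where $\rho$ is the radius.

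Join two maps in a cluster if $\sup_\Omega|S_v-S_{v'}|\le2^{-n^2}$, and let $K$ be the connected component of $S_u$. By the two-constants theorem and \eqref{balls}, $(Z,K)$ is a cluster variable of radius $2^{-cn^2}$. It satisfies \eqref{small} with $a$ a large multiple of $n$, which deals with $H(S_u\mid Z,K)$.

For $H(K\mid Z)$ take $a=\lfloor c_1\eps n\rfloor$. Label the components by binary strings of length $O(n)$, and cut the label of $K$ into $O(1)$ blocks $K_1,K_2,\dots$ of length at most $c_1a$. Let $Z_j$ consist of $Z,K_1,\dots,K_{j-1}$ and one word for each possible value of $K_j$. For the true value this word is $u$, and for the others it is an independent sample from the corresponding conditional law of $u$. Then $H(S_u\mid Z_j)=H(K_j\mid Z,K_1,\dots,K_{j-1})$. Maps in different components have $N(S_v-S_{v'})=O(n^2)$, so $Z_j$ satisfies \eqref{small}. This proves the claim.

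\emph{Step 2: the coupling.} Assume \eqref{small}, and suppose that $H(S_u\mid Z)\gtrsim n$ along a subsequence. Let $w=w_1w_2w_3$, where the $w_j$ are random words of length $a$, and let $X$ have law $\mu$. Take these independent of each other and of $(u,Z)$. Put
\[
D=(Z,w_1),\qquad G=G_u,\qquad Y=S_{uw}X,\qquad W=(w_2,w_3,Y).
\]
By \eqref{balls}, $(Z,w)$ is a cluster variable for $uw$ of radius $2^{Ca}\rho=o(1)$. So $I(G;W\mid D)=o(n)$ by Lemma \ref{cost}.

Within a cluster we have $|S_v-S_{v'}|=2^{O(n)}|G_v-G_{v'}|$ pointwise. By \eqref{small} and Lemma \ref{flat}, whp $\psi_{G_v-G_{v'}}$ is flat on $w_1$ for all pairs of distinct maps in the cluster. The real numbers $\psi_{G_v}(\hat S_{w_1}0)$ then distinguish the maps. Arrange them in a binary tree by repeatedly splitting at a largest gap.

From now on we work under the law $\Q$ of Lemma \ref{couple}, requiring this flatness and the conclusion of Lemma \ref{spread}. We adjoin an independent past $\xi$ and put $\eta=\xi w_3$. Define $X'$ by $G'(S_wX')=G(S_wX)$. Under $\P(dW\mid D,G)$ the variables $w_2,w_3,X$ are independent with their usual laws, and under $\P(dW\mid D,G')$ the same is true of $w_2,w_3,X'$. So, writing $D'=(D,A,G,G',w_3,\xi)$, Lemma \ref{couple}(b) gives $X'\in F$ and
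\begin{equation}\label{indep}
I(w_2;X\mid D')=o(n),\qquad I(w_2;X'\mid D')=o(n).
\end{equation}
It also shows that the law of $w_2$ given $(D',X)$ has mean relative entropy $o(n)$ with respect to the usual law of $w_2$. By Lemma \ref{spread}, with $m=\lfloor\delta_0a\rfloor$,
\begin{equation}\label{rich}
H\big(\big[\log|\lambda_2(w_1w_2,\hat S_{w_3}0)|\big]_m\ \big|\ D',X\big)\ge cm-o(n).
\end{equation}

\emph{Step 3: the displacement $X'-X$.} Let $\v=G-G'$ and $\psi_0=\psi_\v(\hat S_{w_1}0)$. We have $G'(S_wX')-G'(S_wX)=\v(S_wX)$, and $DG'=\mathrm{Id}+O(\rho)$ on $\Omega$. By Taylor's theorem and \eqref{vector},
\[
X'-X=e+O(2^{Ca}\rho|\psi_0|),\qquad\text{where }e=(e_1,e_2)=DS_w(X)^{-1}\v(S_wX).
\]
Taking determinants with $(1,L)$, and using flatness and bounded distortion,
\[
e_2-Le_1=\frac{\psi_\v(\hat S_w(X,L))}{\lambda_2(w,X,L)}=\frac{t\,(1+O(2^{-ca}))}{\lambda_2(w_3,X,L)},\qquad\text{where }t=\frac{\psi_0}{\lambda_2(w_1w_2,\hat S_{w_3}0)}.
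\]
Hence $e$ equals $t\,DS_{w_3}(X)^{-1}(0,1)$ up to a relative error $O(2^{-ca})$. Its length is $\asymp2^{-s}$, where $s=\lfloor-\log(|t|/\lambda_2(w_3))\rfloor$. If $c_1$ is small, then $s\ge a$ and $2^{Ca}\rho|\psi_0|\le2^{-s-a}$. By Lemma \ref{geom}(a), $d\pi_\eta$ takes the value $O(1/\lambda_1(w_3))$ on $DS_{w_3}(X)^{-1}(0,1)$. So by \eqref{contr}, if $\delta_0$ is small,
\begin{equation}\label{move}
\pi_\eta X'=\pi_\eta X+O(2^{-s-m}),\qquad y(X')=y(X)+\tau+O(2^{-s-m}),
\end{equation}
where $\tau=t/\lambda_2(w_3,2^{-m}[X]_m,0)$.

\emph{Step 4: the contradiction.} We apply Lemma \ref{rigid} with
\[
R=y(X),\qquad R'=y(X'),\qquad V=(D',s,[X]_m,[\pi_\eta X]_{s+m}).
\]
Here $s$ is a function of $(D',w_2)$ and $\tau$ is a function of $(V,w_2)$. Given $(D',s)$, the last two entries of $V$ are functions of $X$, and by \eqref{move} they are determined by $X'$ up to $O(1)$ possibilities. The two information hypotheses therefore follow from \eqref{indep}.

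To see that $R$ is sparse, fix $\theta\in(\gamma_2,1)$ and list the intervals on which $J_2(i,k)\le\theta k$, where $J_2$ is evaluated at $(\eta,X)$. For $i+k\le s+m$ these lists are determined by $(V,[R]_i)$. The number $|\psi_0|$ lies between the gap at the vertex $A$ and $2^{c_1a}$ times that gap. So $s$ is within $O(n)$ of a number determined by $(D,A)$. By Lemma \ref{couple}(a), the expected number of unlisted scales is at most $k+O(n)\sup_i\P(J_2(i,k)>\theta k)$. Sparseness now follows from Lemma \ref{uniform}.

Since $|\tau|\asymp2^{-s}$, Lemma \ref{rigid} gives $H([\tau]_{s+m}\mid V)=o(n)$. But given $(D',X)$, the integer $s$ takes $O(n)$ values, and $(s,[\tau]_{s+m})$ determines the variable in \eqref{rich} up to $O(1)$ possibilities. This contradicts \eqref{rich}.
\end{proof}

It remains to find cluster variables that carry little information. We begin with the case where the projections are not full.

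\begin{prop}\label{case1}
In the setting of Theorem \ref{main}, if $\gamma_1<1$ then $h\le h_1$.
\end{prop}

\begin{proof}
Let $u$ be a random word of length $n$, independent of $(\xi,\omega)$, and put $R'=\pi_\xi S_uX$. We first show that, for every fixed $B$,
\begin{equation}\label{scalar}
H([R']_{Bn}\mid\xi,X)\le h_1n+o(n).
\end{equation}
Fix a small $\eps>0$ and let $m=\lfloor\eps n\rfloor$. Let $b$ consist of the suffix $u'$ of $u$ of length $\lceil C\eps n\rceil$, the sign of $r(\xi,u)$, and $[\log|r(\xi,u)|]_{2m}$. Then $H(b)=O(\eps n)$.

Consider an integer $s\in[\chi_1n,Bn]$. Write $X=S_wX'$, where $w$ is the prefix of $\omega$ of length $\lfloor s/\chi_1\rfloor-n$. Put $V=(\xi,b,w)$, $\eta=\xi u'w$ and $\tau=\pi_\xi(S_{uw}0)$. By Lemma \ref{geom}(a) there is a number $\tilde r$, determined by $V$, such that
\[
R'=R+\tau+O(|\tilde r|2^{-2m}),\qquad\text{where }R=\tilde r\,\pi_\eta X'.
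\]
Whp $|\tilde r|=2^{-s+o(n)}$. We restrict to this event, which changes the entropies below by $o(n)$.

The pair $(\eta,X')$ has the law of $(\xi,X)$, so $R$ is sparse by Lemma \ref{uniform}. Given $V$, the variables $R$ and $\tau$ are independent. Moreover
\[
I(\tau;[R']_{s+m}\mid[R']_s,V)\le H([R']_{s+m}\mid[R']_s,\xi)-H([R]_{s+m}\mid[R]_s,V)+O(1)=o(n),
\]
because both entropies are $\gamma_1m+o(n)$ by Lemma \ref{uniform}. Lemma \ref{rigid} now gives
\[
H([R']_{s+m}\mid[R']_s,\xi,b,X)=H([\tau]_{s+m}\mid[\tau]_s,V)+o(n)=o(n).
\]
Sum this over $O(B/\eps)$ consecutive windows, and add $H(b)$ and $H([R']_{\chi_1n}\mid\xi)=h_1n+o(n)$. Letting $\eps\to0$ proves \eqref{scalar}.

By Lemma \ref{twist}(b), whp $\pi_\xi$ shrinks no distance between the points $S_vX$, $v\in\I^n$, by a factor of more than $2^{Cn}$. Hence also $H([S_uX]_{Bn}\mid X)\le h_1n+o(n)$ for every $B$.

Now let $n$ satisfy \eqref{tame}, and let $w=\omega|B_0n$ for a large integer $B_0$. By Lemma \ref{flat}, whp all non-zero $\psi_{S_v-S_{v'}}$ with $v,v'\in\I^n$ are flat on $w$. Put $Z=(\omega,[S_uX]_{Bn})$ on this event and $Z=(\omega,u)$ otherwise, so that $I(u;Z)\le h_1n+o(n)$. By \eqref{vector} and \eqref{balls}, for large $B$ this is a cluster variable for $uw$ of radius $2^{-n}$, and $N(S_{vw}-S_{v'w})=O(n)$ for distinct maps in a cluster.

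Let $Y=S_{uw}X^*$, where $X^*$ is a new independent point with law $\mu$. By \eqref{chain} and Lemma \ref{cost},
\[
nh_0=I(u;Y)\le I(u;Z)+I(u;Y\mid Z)\le h_1n+o(n).
\]
So $\gamma_2=0$ and Proposition \ref{key} applies. By analyticity, $S_{uw}$ and $w$ determine $S_u$. Therefore $H(S_u)\le I(u;Z)+H(S_{uw}\mid Z)\le h_1n+o(n)$.
\end{proof}

When the projections are full we show instead that typical cylinders through a given point follow the same curve.

\begin{lma}\label{curves}
For almost every $(\xi,\omega)$ there is a real polynomial $P=P_{\xi,\omega}$, of degree less than $\chi_2/\chi_1$, such that
\begin{equation}\label{tube}
|y-P\circ\pi_\xi|\le2^{-\chi_2n+o(n)}\qquad\text{on }S_{\omega|n}(U).
\end{equation}
If $\gamma_1=1$ and $\gamma_2<1$, then $P$ is almost surely a function of $(\xi,X)$.
\end{lma}

\begin{proof}
In the chart $(\pi_\xi,y)$, the image under $S_{\omega|n}$ of a small horizontal disc about $\Pi(\sigma^n\omega)$ is the graph of a holomorphic function $g_n$. By Lemma \ref{geom}(b), the image of a small ball about that point lies within vertical distance $O(\lambda_2(\omega|n))$ of this graph. In particular $|g_{n+1}-g_n|\lesssim\lambda_2(\omega|n)$ on the disc of radius $c\lambda_1(\omega|n)$ about $T_1$.

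Let $d=\lceil\chi_2/\chi_1\rceil$. By Cauchy's estimates, the Taylor polynomials of $g_n$ at $T_1$ of degree $d-1$ converge to some $P$. On a disc of radius $c\lambda_1(\omega|n)$, the same estimates give
\[
|g_n-P|\le\sum_{j<n}2^{-\chi_2j-d\chi_1(n-j)+o(n)}+\sum_{j\ge n}2^{-\chi_2j+(d-1)\chi_1(j-n)+o(j)}\le2^{-\chi_2n+o(n)}.
\]
Applying this at level $n-O(1)$ gives \eqref{tube}. Note that $P(T_1)=T_2$.

Suppose that the last assertion fails. Let $\omega^1,\omega^2$ be conditionally independent copies of $\omega$ given $(\xi,X)$. We use superscripts for the associated objects. There are $1\le k<\chi_2/\chi_1$ and $M$ such that, with positive probability,
\begin{equation}\label{contact}
(P^2-P^1)(t)=b(t-T_1^1)^k+O(M|t-T_1^1|^{k+1})\quad\text{near }T_1^1,\qquad1/M\le|b|\le M.
\end{equation}
Obtain $\omega^0$ from $\omega^1$, and $\omega^3$ from $\omega^2$, by resampling all letters after the $n$th. Put $l=2^{-\chi_1n}$ and $\rho=l^\delta$, where $\delta>0$ and $k+\delta<\min\{k+1,\chi_2/\chi_1\}$. Condition on $(\xi,\omega^0)$ and use the coordinates
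\[
t=(\pi_\xi-T_1^0)/l,\qquad\zeta=(y-P^0\circ\pi_\xi)/l^k.
\]
Let $t_1,t_3$ be the $t$-coordinates of $X^1,X^3$. Fix $\theta\in(\gamma_2,1)$ and $0<\eps<(1-\theta)/k$. After discarding events of probability $o(1)$, we have the following three facts.
\begin{enumerate}[(i)]
\item We have $|t_1|,|t_3|\le2^{o(n)}$. The law of $t_1$, and the law of $t_3$ given $(\omega^1,\omega^2)$, give mass at most $2^{o(n)}r$ to intervals of length $r\ge\rho l^{k-1}$. This follows from Lemma \ref{ly}(b), since $\gamma_1=1$. In particular we may assume that $|t_3-t_1|\ge2\rho^\eps$.
\item On the event \eqref{contact}, $X^3$ is within $\rho$ of the curve $\zeta=b(t-t_1)^k$. Indeed, $X^3$ satisfies \eqref{tube} for $P^2$. The polynomials $P^0$ and $P^1$ satisfy \eqref{tube} on the same cylinder, so they agree to within $2^{-\chi_2n+o(n)}$ for $|t|\le2^{o(n)}$.
\item By Lemma \ref{uniform}, $J_2(s,m)\le\theta m$ at $X^3$, where $2^{-s}\asymp l^k$ and $2^{-m}\asymp\rho$.
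\end{enumerate}
Consider the squares of side $2^{-s-m}$ in the chart $(\pi_\xi,y)$ which have the property in (iii) and meet $\{|t|,|\zeta|\le2^{o(n)}\}$. Each column contains at most $2^{\theta m+o(n)}$ of them. Enlarge them by a factor $2^{o(n)}$ and call their union $E$. Its area in the coordinates $(t,\zeta)$ is $|E|\le2^{o(n)}\rho^{1-\theta}$.

On the event where \eqref{contact} and (i)--(iii) hold, the set
\[
\Gamma=\{(t,\zeta):|\zeta-b(t-t_1)^k|\le\rho,\ \rho^\eps\le|t-t_1|\le2^{o(n)}\}
\]
lies in $E$ over the interval $|t-t_3|\le\rho l^{k-1}$. Put $\Gamma=\emptyset$ if $(\omega^1,\omega^2)$ has been discarded or fails \eqref{contact}. By (i) for $t_3$, the event has conditional probability at most
\begin{equation}\label{cs}
2^{o(n)}\rho^{-1}\,\E|\Gamma\cap E|\le2^{o(n)}\rho^{-1}|E|^{1/2}\big(\E|\Gamma\cap\Gamma'|\big)^{1/2},
\end{equation}
where $\Gamma'$ is an independent copy of $\Gamma$, with parameters $(b',t_1')$.

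Where $\Gamma$ and $\Gamma'$ meet, the function $\ln|b(t-t_1)^k|-\ln|b'(t-t_1')^k|$ is $O(\rho^{1-k\eps})$. Its derivative is $k(t_1-t_1')/((t-t_1)(t-t_1'))$. Hence
\[
|\Gamma\cap\Gamma'|\le\frac{2^{o(n)}\rho^{2-k\eps}}{|t_1-t_1'|+\rho},
\]
and (i) for $t_1$ gives $\E|\Gamma\cap\Gamma'|\le2^{o(n)}\rho^{2-k\eps}$. So \eqref{cs} is at most $2^{o(n)}\rho^{(1-\theta-k\eps)/2}$, which tends to $0$. This contradicts the positive probability of \eqref{contact}.
\end{proof}

\begin{prop}\label{case2}
If $\gamma_1=1$ and $\gamma_2<1$, then $h\le h_0$.
\end{prop}

\begin{proof}
Fix $\eps>0$ and let $n$ satisfy \eqref{tame}. Write $u=\omega|n=u_1u_2$, where $|u_2|=\lfloor\eps n\rfloor$. By Lemma \ref{curves}, the chart
\[
\Psi=\big(2^{\chi_1|u_1|}(\pi_\xi-T_1),\ 2^{\chi_2|u_1|}(y-P\circ\pi_\xi)\big)
\]
near $X$ is determined by $(\xi,X)$. Whp the map $\Phi=\Psi\circ S_{u_1}$ satisfies $|\Phi|\le2^{o(n)}$ and $|\det D\Phi|\ge2^{-o(n)}$ on $U$. On this event let $Z$ consist of $\xi$, $X$, $u_2$ and the Taylor coefficients of $\Phi$ at $S_{u_2}0$ of order at most $k$, recorded to accuracy $2^{-B\eps n}$. Otherwise let $Z=(\xi,X,u)$. Here $B$ and then $k$ are large constants independent of $\eps$. By \eqref{chain}, $I(u;Z)\le nh_0+O(\eps n)+o(n)$.

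The set $S_{u_2}(U)$ has diameter $O(2^{-c\eps n})$. So on it, two maps $\Phi,\Phi'$ with the same value of $Z$ differ by $O(2^{-B\eps n})$. By the inverse function theorem, $\Phi'^{-1}\circ\Phi=S_{u_1'}^{-1}\circ S_{u_1}$ is defined there and is within $2^{-B\eps n+o(n)}$ of the identity. Conjugating by $S_{u_2}$ and using \eqref{balls}, we find that $Z$ is a cluster variable of radius $2^{-\eps n}$. By Proposition \ref{key},
\[
H(S_u)\le I(u;Z)+H(S_u\mid Z)\le nh_0+O(\eps n)+o(n).
\]
Let $n\to\infty$ and then $\eps\to0$.
\end{proof}

We can now assemble the proofs of the results stated in \S2.

\begin{proof}[Proof of Theorems \ref{main} and \ref{tri}]
By the subadditive ergodic theorem, $-\frac1n\log\P(S_{\omega|n})\to h$ almost surely. So for large $n$ the map $S_{\omega|n}$ lies in a fixed set of at most $2^{(h+\eps)n}$ maps, each with $\lambda_k\le2^{-(\chi_k-\eps)n}$ for $k=1,2$. By Lemma \ref{geom}(c), the image of $\Omega$ under such a map is covered by $O(1)$ balls of radius $2^{-(\chi_1-\eps)n}$. It is also covered by $O(2^{(\chi_2-\chi_1)n})$ balls of radius $2^{-(\chi_2-\eps)n}$. Thus $\mu$ is carried by a set of packing dimension at most $\dl\mu+O(\eps)$, and its upper local dimension is almost everywhere at most $\dl\mu$.

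By Lemma \ref{ly}(a) it remains to show that $\gamma_1+\gamma_2\ge\dl\mu$. If $\gamma_1=1$ and $\gamma_2\ge1$ this is trivial. If $\gamma_1=1$ and $\gamma_2<1$, Proposition \ref{case2} gives $\gamma_2\ge(h-\chi_1)/\chi_2$. If $\gamma_1<1$, we claim that $\gamma_1\ge h/\chi_1$. For Theorem \ref{main} this is Proposition \ref{case1}. For Theorem \ref{tri} it is part of the hypothesis: there $\pi_\xi$ is a uniformly bi-Lipschitz function of $x$, so $\gamma_1=\dim\pi(\mu)$ by Lemma \ref{uniform}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sets}]
Let $s_0<s\le2$, so that $\sum_w\phi^s(w)<\infty$. Cover $F$ by the cylinders of the shortest words $w$ with $\alpha_{\lceil s\rceil}(w)\le r$. By Lemma \ref{geom}(c), each is covered by $O(r^{-s}\phi^s(w))$ balls of radius $r$. Hence the upper box dimension of $F$ is at most $\min\{2,s_0\}$.

The proof of Theorem \ref{main} also applies to the iterate $\{S_w\}_{|w|=n}$, with any positive weights. Indeed, the iterate has the same $\hat F$, $\pi_\xi$ and $\theta_\xi$, so Lemmas \ref{zariski} and \ref{twist} hold for it. It is tame, because a separation bound at one level passes to lower levels on appending a common suffix.

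Let $s<\min\{2,s_0\}$, so that $\sum_{|w|=n}\phi^s(w)\to\infty$. Give the iterate weights proportional to $\phi^s(w)$. By bounded distortion, its entropy $h'$ and exponents $\chi_k'$ satisfy
\[
h'=\log\sum_{|w|=n}\phi^s(w)+\min\{s,1\}\chi_1'+\max\{s-1,0\}\chi_2'+O(1).
\]
For large $n$ the resulting measure on $F$ has Lyapunov dimension at least $s$. Hence $\dim_{\mathrm H}F\ge s$.
\end{proof}

\end{document}
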